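\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\T}{T}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\p}[1]{\medskip\noindent{\bf #1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{mthm}{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Local Weil--Petersson isometries via Teichm\"uller discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the germs of holomorphic maps between Teichm\"uller spaces that preserve the Weil--Petersson metric tensor up to a constant. Every such germ extends to a totally geodesic embedding given by an orbifold covering. When the domain has complex dimension at least two, the same holds for minimal immersions. This extends the theorems of Masur--Wolf and Brock--Margalit from global isometries to local maps of arbitrary codimension.
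\end{abstract}

\maketitle

\section{Introduction}

Our aim is to show that the rigidity of the Weil--Petersson metric is local, and that it persists in every codimension. Surfaces are connected, oriented, hyperbolic and of finite type. The surface $S_{g,n}$ has genus $g$ and $n$ punctures, and we assume that $\xi(S_{g,n})=3g-3+n$ is positive. We write $\T(S)$ for Teichm\"uller space, $g_S$ for its Weil--Petersson metric tensor, and $\Mod(S)$ for the extended mapping class group.

Masur and Wolf \cite{MW} showed that all isometries of $\T(S)$ come from $\Mod(S)$, leaving three surfaces which were settled by Brock and Margalit \cite{BM}. Bowditch proved the analogue for quasi-isometries, with finitely many surfaces excluded \cite{Bo}. In positive codimension, coverings give totally geodesic embeddings \cite{ALS,Se}. Serv\'an proved that totally geodesic algebraic subvarieties of moduli space do not deform \cite{Se}, and the preprint \cite{X} shows that those of dimension other than two come from coverings. For the Teichm\"uller metric, distance-preserving embeddings were classified by Benirschke and Serv\'an \cite{BS}. Each of these results starts from a global object.

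We start from a germ, and we do not assume that it is totally geodesic. Let $U\subset\T(S)$ be a nonempty connected open set. A smooth map $I\colon U\to\T(S')$ is a \emph{homothetic immersion} if $I^*g_{S'}=\lambda g_S$ for a constant $\lambda>0$.

Let $Z$ be the kernel of the action of $\Mod(S)$ on $\T(S)$. It has order two for $S_{1,1}$, $S_{1,2}$ and $S_{2,0}$, has order four for $S_{0,4}$, and is trivial otherwise. The orbifold $S/Z$ has the same Teichm\"uller space as $S$. Let $O_5$ be the sphere with five cone points of order two, so that $\T(O_5)=\T(S_{0,5})$ as complex manifolds. A finite orbifold covering $h\colon S'\to O$, which may reverse orientation, induces a map $h^*\colon\T(O)\to\T(S')$.

\begin{mthm}
Let $I\colon U\to\T(S')$ be a homothetic immersion. Suppose either that $I$ is holomorphic or antiholomorphic, or that $\xi(S)\ge2$ and $I$ is minimal. Then $I$ is the restriction of $h^*$ for a finite orbifold covering $h\colon S'\to O$, where
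\begin{enumerate}
\item $O=S/Z$ and $\lambda=\deg(h)/|Z|$, or
\item $S=S_{0,5}$, $O=O_5$ and $\lambda=\deg(h)/4$.
\end{enumerate}
Conversely, each of these maps $h^*$ is a totally geodesic homothetic embedding of $\T(S)$.
\end{mthm}

The case $S'=S$ gives a local form of the theorem of \cite{MW,BM}.

\begin{cor}\label{local}
Every Riemannian isometry between connected open subsets of $\T(S)$ is the restriction of an element of $\Mod(S)$.
\end{cor}

Some hypothesis on $I$ is necessary. If $\xi(S')$ is large, the Janet--Cartan theorem gives local isometric immersions through every point of $\T(S')$ \cite[\S3.1]{Gr}. The one case of minimal immersions that we do not settle is that of $\xi(S)=1<\xi(S')$ with $I$ neither holomorphic nor antiholomorphic. Case (2) does occur: a fourfold covering $S_{2,0}\to O_5$ embeds $\T(S_{0,5})$ isometrically in $\T(S_{2,0})$.

The study of germs of holomorphic isometries goes back to Calabi \cite{Ca}. For bounded symmetric domains it was taken up by Clozel--Ullmo and Mok \cite{CU,Mok}, and Mok found examples there that are not totally geodesic.

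The proof runs as follows. We first continue $I$ to all of $\T(S)$. We then restrict it to the Teichm\"uller disc of a filling pair of curves. Although $I$ is not known to be equivariant, some limit of its translates by Dehn twists is recurrent. For this limit the number of twists can be made a continuous variable, and differentiating in that variable gives an exact identity between hyperbolic lengths. The identity forces equality in a Schwarz lemma, so $I$ preserves Teichm\"uller distance and \cite{BS} applies.

\section{Preliminaries}

We collect the results to be used. The symbols $c_0,c_1,c_2,c_3$ denote nonzero constants that do not depend on the surface.

\p{Teichm\"uller metric.} This is the Kobayashi metric of $\T(S)$ \cite{Ro,EK}. So if $f\colon\HH\to\T(S)$ is holomorphic, points at hyperbolic distance $R$ have $e^R$-quasiconformally equivalent images. Hyperbolic and extremal lengths on the two images differ by a factor of at most $e^R$.

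Nonzero measured foliations $A,B$ satisfy
\begin{equation}\label{gm}
i(A,B)^2\le\Ext_A(X)\Ext_B(X),
\end{equation}
with equality exactly when they are, up to scale, the horizontal and vertical foliations of a quadratic differential on $X$. A quadratic differential is determined by, and depends continuously on, its filling pair of foliations \cite{GM}.

We use the following theorem \cite[Theorem 1.1, Appendix A]{BS}, with covering constructions described as in \cite[\S1]{Se}.

\begin{thm}\label{bs}
Let $\Sigma,\Sigma'$ be closed surfaces with finite subsets $B,B'$, where $2\operatorname{genus}(\Sigma)+|B|\ge5$. A holomorphic map $\T(\Sigma-B)\to\T(\Sigma'-B')$ that preserves Teichm\"uller distance is given by pulling back complex structures under a branched covering $h\colon\Sigma'\to\Sigma$, such that $h^{-1}(B)$ is the union of $B'$ and the ramification points of $h$.
\end{thm}

\p{Coverings.} The Weil--Petersson metric is dual to the norm $\int_X|\phi|^2\rho^{-2}$ on the space $Q(X)$ of integrable holomorphic quadratic differentials. Here $\rho$ is the hyperbolic metric of the surface or orbifold $X$. The metric is real-analytic and K\"ahler, and a covering $h\colon S'\to O$ multiplies it by $\deg h$. If $h$ is regular, the image of $h^*$ is the fixed set of a group of isometries, and so is totally geodesic. The same follows for any $h$ by passing to a further cover that is regular over $O$.

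\p{Projective structures.} The projective structures on $X$ with standard cusps form an affine space over $Q(X)$, which contains the Fuchsian structure $P_F(X)$. Consider the variety of $\mathrm{PSL}_2(\C)$ characters that are parabolic at the punctures. By simultaneous uniformization, its tangent space at the Fuchsian group is $Q(X)\oplus\overline{Q(X)}$. The summands come from varying the projective structure on $X$ and on its mirror image. The Ahlfors--Weill formula gives, for surfaces and orbifolds alike,
\begin{equation}\label{dbar}
\langle\bar\partial_vP_F,v\rangle=c_1\|v\|^2
\end{equation}
for each tangent vector $v$; see \cite{AW,Mc}. Together with Wolpert's duality formula \cite{W1}, it also shows that the Fenchel--Nielsen twist vector of a curve $\alpha$ has $Q(X)$-component $c_2\,\partial\ell_\alpha$.

\p{Noded surfaces.} For this paragraph see \cite{Ma,W3,W4}. The Weil--Petersson completion of $\T(S)$ is obtained by adding marked noded surfaces. Length functions extend continuously to it, with values in $[0,\infty]$. Let $N$ be a noded surface with pinched curves $\alpha_1,\dots,\alpha_r$. At the $j$th node take canonical cusp coordinates $x_j^\pm$, scaled so that the discs $|x_j^\pm|<2$ are disjoint. Deform $N$ away from these discs with parameters $s$, and plumb by $x_j^+x_j^-=t_j$. This gives a universal family of stable curves over a polydisc with coordinates $z=(t,s)$. Put
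\[ t_j=e^{2\pi iw_j},\qquad y_j=\im w_j. \]
Then $(w,s)$ are holomorphic coordinates on the part of $\T(S)$ near $N$, and convergence to $N$ means $z\to0$. A Dehn twist about $\alpha_j$ adds $1$ to $w_j$. The $\alpha_j$ are the cores of disjoint annuli of moduli $y_j$. As $z\to0$, the hyperbolic metrics converge smoothly away from the nodes, and $\ell_{\alpha_j}y_j\to\pi$. After a linear change of $s$,
\begin{equation}\label{asym}
g_S=(1+o(1))\,c_0\Big(\sum_j\frac{|dw_j|^2}{y_j^3}+|ds|^2\Big).
\end{equation}
In particular, for $X$ near $N$ the Weil--Petersson distance $d$ satisfies
\begin{equation}\label{dist}
1/y_j(X)\le C\,d(X,N)^2.
\end{equation}

\p{Discs of filling pairs.} Let $A=\sum a_j\alpha_j$ and $B=\sum b_k\beta_k$ be weighted multicurves that together fill $S$. Their dual cell decomposition has one quadrilateral for each point of $\alpha_j\cap\beta_k$, and every puncture is a vertex. For $\tau\in\HH$, make this quadrilateral a parallelogram with sides $b_k$ and $a_j\tau$. The resulting surfaces $X_\tau(A,B)$ form a Teichm\"uller disc, on which $\Ext_A=i(A,B)/\im\tau$. Exchanging $A$ and $B$ replaces $\tau$ by $-1/\tau$.

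Let $N$ be the noded surface obtained by making the horizontal cylinders infinitely tall, and let $\mu_j=a_j/i(\alpha_j,B)$. Then $X_\tau(A,B)$ is a plumbing of $N$, in flat coordinates, with parameters $e^{2\pi i\mu_j\tau}$. Universality gives, for large $\im\tau$:
\begin{equation}\label{flat}
w_j-\mu_j\tau\ \text{ and }\ z\ \text{ are holomorphic functions of }\ (e^{2\pi i\mu_k\tau})_k\ \text{ near }0.
\end{equation}

\p{Curvature.} The next lemma is the usual Gauss equation argument for minimal K\"ahler submanifolds (compare \cite{DR}), combined with Schumacher's observation that $g_{S'}$ is strongly negatively curved \cite{Sc}.

\begin{lem}\label{minimal}
If $\xi(S)\ge2$, a minimal homothetic immersion $I$ is holomorphic or antiholomorphic.
\end{lem}

\begin{proof}
Write a complexified tangent vector to $\T(S')$ as $V=V'+V''$, where $V'$ and $\overline{V''}$ are harmonic Beltrami differentials. Given $V,W$, let $F(p,q)=V'(p)W''(q)-W'(p)V''(q)$. By the Tromba--Wolpert formula \cite{W2}, the complex sectional curvature $K(V,W)=R(V,W,\overline W,\overline V)$ is a negative multiple of
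\[ \iint G(p,q)\big(F(p,p)\overline{F(q,q)}+|F(p,q)|^2\big), \]
where $G$ is the kernel of $(2-\Delta)^{-1}$. This kernel is positive both pointwise and as an operator. So $K\le0$, with equality only if $F=0$.

Rescale so that $\lambda=1$, and let $V_a$ be the images of a unitary frame of type $(1,0)$. The domain is K\"ahler, so its own curvature vanishes on each pair $V_a,V_b$. Summing the Gauss equation and using minimality gives
\[ \sum_{a,b}K(V_a,V_b)=\sum_{a,b}|\mathrm{II}(V_a,\overline V_b)|^2\ge0. \]
Hence $V'\otimes W''=W'\otimes V''$ for all $V,W$ in the span of the $V_a$. If some $V$ in the span had $V'$ and $V''$ both nonzero, the span would be one-dimensional. So the span has pure type, and by continuity the type is constant on $U$.
\end{proof}

\section{Analytic continuation}

In this section we remove the locality. We use Calabi's normalized potentials \cite{Ca}, and the Schwarz lemma makes up for the incompleteness of the target.

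\begin{prop}\label{extend}
Every germ $I$ of a holomorphic homothetic immersion from $\T(S)$ to $\T(S')$ extends to all of $\T(S)$.
\end{prop}

\begin{proof}
Realize $\T(S)$ as a simply connected domain in $\C^{\xi(S)}$. We first show that if $X$ and $I(X)$ lie in given compact sets, then $I$ converges on a ball about $X$ of definite radius.

Let $\Phi$ and $\Phi'$ be the K\"ahler potentials at $X$ and $I(X)$ whose Taylor series have no purely holomorphic or antiholomorphic terms. Then $\Phi'\circ I=\lambda\Phi$. In Bochner's normal coordinates at $I(X)$,
\[ \Phi'=|u|^2+\sum_{|a|,|b|\ge2}c_{ab}u^a\bar u^b,\qquad|c_{ab}|\le C^{|a|+|b|}. \]
The constant and the size of the chart are uniform on compact sets. Restrict $I$ to a complex line through $X$, and write it as $u(\zeta)=\sum_{k\ge1}u_k\zeta^k$. Let $[\,\cdot\,]_k$ denote the coefficient of $\zeta^k$. Comparing coefficients of $\zeta^k\bar\zeta^k$ gives
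\[ |u_k|\le C^k+\sum_{|a|\ge2}C^{|a|}\,\big|[u^a]_k\big|. \]
The right side involves only $u_1,\dots,u_{k-1}$. After enlarging $C$, induction shows that $\sum|u_k|\zeta^k$ is majorized by the convergent solution of
\[ v=\frac{C\zeta}{1-C\zeta}+\frac{C^2v^2}{1-Cv},\qquad v(0)=0. \]
This bound does not depend on the line, and gives the definite radius.

Now suppose that $I$ is defined on a Euclidean ball whose closure lies in $\T(S)$. Being Lipschitz, $I$ extends to a map of the closed ball into the completion of $\T(S')$. Suppose a boundary point goes to a noded surface, and let $\ell(\rho)$, for $0\le\rho<1$, be the length of a pinched curve along the corresponding radius. By \eqref{dist}, $\ell(\rho)=O((1-\rho)^2)$. But the radius lies in a holomorphic disc, so $\ell(\rho)\ge\ell(0)(1-\rho)/(1+\rho)$. This is a contradiction.

The image of the ball is therefore relatively compact in $\T(S')$, and by the first step $I$ extends to a larger ball. So each germ extends to the largest concentric ball in $\T(S)$, and hence along every path. The monodromy theorem finishes the proof. The equation $I^*g_{S'}=\lambda g_S$ persists by analyticity.
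\end{proof}

\section{Fractional Dehn twists}

Here we interpolate between the quasi-Fuchsian structures obtained by applying powers of Dehn twists to one end. The idea is that of Thurston's Dehn surgery parameter, as used by Neumann and Zagier \cite{NZ}. The shape of the answer is suggested by classical conformal blocks \cite{NRS}. Asymptotic expansions of related quantities appear in \cite{MS,MZ}.

\begin{prop}\label{twist}
Let $N$ be a noded surface with pinched curves $\alpha_1,\dots,\alpha_r$. There are projective structures $P(z,\zeta,\epsilon)$ on the fibres over $z$, depending holomorphically on $(z,\zeta,\epsilon)$ near $0\in\C^{\xi(S)}\times\C^{\xi(S)}\times\C^r$, with the following property. For $X,Y\in\T(S)$ near $N$ and $\nu\in\R^r$, put
\[ P[X,Y;\nu]=P\big(z(X),\overline{z(Y)},\epsilon\big),\qquad\epsilon_j=\frac1{w_j(X)-\overline{w_j(Y)}+\nu_j}. \]
Then
\[ P[X,X;0]=P_F(X),\qquad\frac{\partial}{\partial\nu_j}\Big|_{\nu=0}P[X,X;\nu]=c_3\,\partial(\ell_{\alpha_j}^2). \]
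\end{prop}

\begin{proof}
We omit the index $j$ when discussing a single collar. On the collar put $u^\pm=(\log x^\pm)/2\pi i$, so that $u^++u^-=w$. We consider projective structures on the fibres that have standard cusps at the punctures, and whose Schwarzian on each collar is $\phi\,(du^\pm)^2$ with $\phi$ holomorphic in $(x^+,x^-)$. Locally these form a torsor under the square of the relative dualizing sheaf, twisted by the punctures. This sheaf has no $H^1$ on the fibres. So the structures form a holomorphic affine bundle $\PP$ of rank $\xi(S)$ over a small polydisc. The Fuchsian structure of $N$ is a point $P_0\in\PP$, at which $\phi=0$.

\emph{Step 1: a normal form on the collar.} Let $\mathcal A$ be the Banach space with $\ell^1$-basis $1,(x^+)^k,(x^-)^k$, for $k\ge1$. The relation $x^+x^-=t$ makes it a Banach algebra, whose product depends holomorphically on $t$ for $|t|<1$. With primes denoting $d/du^+$, consider the equation
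\[ \phi=-\frac\delta2(1+v')^2+\frac{v'''}{1+v'}-\frac32\Big(\frac{v''}{1+v'}\Big)^2. \]
The unknowns are $\delta\in\C$ and a series $v$ with no constant term and with $v'''\in\mathcal A$. The linearization at zero is the isomorphism $(\delta,v)\mapsto v'''-\delta/2$. So there is a solution depending holomorphically on $P\in\PP$ near $P_0$.

In the coordinates $\hat u^\pm=u^\pm\pm v$, the structure $P$ has constant Schwarzian $-\delta/2$. Its developing map therefore sends $\partial/\partial\hat u^+$ to a M\"obius vector field $V$. The holonomy around the collar is $\exp V$, and its complex length $L$ satisfies $L^2=\delta$. On the central fibre $\delta=-2\phi(0,0)$, and these values can be prescribed freely at the nodes. So $(z,\delta_1,\dots,\delta_r)$ is a submersion at $P_0$.

\emph{Step 2: matching the pieces.} Let $\mathcal R$ be the product of the character varieties of the pieces of $N$. Near the Fuchsian point it is smooth, and the squared traces of the boundary loops form a submersion. Let $\mathcal R_\delta$ be the level set where the punctures of $S$ are parabolic and both sides of $\alpha_j$ have squared length $\delta_j$.

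Holonomy maps the structures with given $(z,\delta)$ into $\mathcal R_\delta$. It does the same for the structures with the same $\delta$ on the mirror image of the fibre over $\bar\zeta$. At $(z,\zeta,\delta)=0$ these two maps are immersions with complementary tangent spaces $Q(N)$ and $\overline{Q(N)}$, where $Q(N)$ is the sum over the pieces. By the implicit function theorem there is a unique pair $(P,\widetilde P)$ near $(P_0,\overline P_0)$ with equal holonomy on each piece, and it depends holomorphically on $(z,\zeta,\delta)$.

\emph{Step 3: crossing a collar.} Let $\tilde u^\pm$ be the normal coordinates of $\widetilde P$, which are close to $\bar u^\pm$. Let $D$ be a developing map of $P$. Let $\widetilde D^\pm$ be the developing map of $\widetilde P$ that has the same holonomy as $D$ on the piece at the $\pm$ end of the collar. There are points $p^\pm\in\C P^1$ and numbers $a^\pm$ with
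\[ D=\exp(\pm\hat u^\pm V)p^\pm,\qquad\widetilde D^\pm=\exp\big(\pm(\tilde u^\pm+a^\pm)V\big)p^\pm. \]
The number $a^\pm$ can be read off near the circle $|x^\pm|=3/4$, without crossing the collar. At the origin we may take $D=u^\pm$ and $\widetilde D^\pm=\bar u^\pm$ there. So $a^\pm$ is a holomorphic function of $(z,\zeta,\delta)$ on a full neighborhood of $0$. Put $a=a^++a^-$.

Now let $z=z(X)$ and $\zeta=\bar z$. Then $p^-=\exp(wV)p^+$ and $\tilde u^++\tilde u^-=\bar w$, so
\[ \widetilde D^-=\exp(\Theta V)\,\widetilde D^+,\qquad\Theta=w-\bar w-a(z,\bar z,\delta). \]
Thus the holonomies of $P$ and $\widetilde P$ on $S$ differ by twisting along each $\alpha_j$ by $\exp(\Theta_jV_j)$.

As $X\to N$, convergence of the hyperbolic metrics gives $P_F(X)\to P_0$. By uniqueness, $P_F(X)$ and its mirror image are the pair of Step 2 for $\delta_j=\ell_{\alpha_j}^2$. For this pair $\widetilde D^+=\widetilde D^-$, so $\Theta_j\ell_{\alpha_j}\in2\pi i\Z$. Since $\ell_{\alpha_j}y_j\to\pi$, we have $\Theta_j\ell_{\alpha_j}=2\pi i$ near $N$.

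\emph{Step 4: the interpolation.} Solve the equations
\[ L_j=\frac{2\pi i\,\epsilon_j}{1-\epsilon_j\,a_j(z,\zeta,L_1^2,\dots,L_r^2)} \]
for $L_j(z,\zeta,\epsilon)$ near $0$. Let $P(z,\zeta,\epsilon)$ be the structure of Step 2 with $\delta_j=L_j^2$. For $P[X,X;\nu]$ the equations read $\Theta_j+\nu_j=2\pi i/L_j$. At $\nu=0$ they are solved by $L_j=\ell_{\alpha_j}$, which gives the first assertion.

In general they give $\exp(\Theta_jV_j)=\exp(-\nu_jV_j)$. So the holonomies of $P$ and $\widetilde P$ differ by twists of lengths $\nu_jL_j$, in a direction fixed by the orientation of $S$. Differentiate in $\nu_j$ at $\nu=0$. The derivatives of the two holonomies lie in $Q(X)$ and $\overline{Q(X)}$, and up to a universal sign their difference is $\ell_{\alpha_j}$ times the twist vector. Taking $Q(X)$-components gives the second assertion.
\end{proof}

\section{Teichm\"uller discs}

Fix $\lambda>0$ and simple closed curves $\alpha,\beta$ that fill $S$. Put $\iota=i(\alpha,\beta)$ and $X_\tau=X_\tau(\alpha,\beta)$. Let $\F$ be the set of holomorphic maps $f\colon\HH\to\T(S')$ with $f^*g_{S'}=\lambda X^*g_S$. This section proves the following.

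\begin{prop}\label{disc}
For each $f\in\F$ there are multicurves $\alpha'=\sum\alpha_j$ and $\beta'$ in $S'$, with all weights equal to $1$, such that
\[ f(\tau)=X_\tau(\alpha',\beta')\qquad\text{and}\qquad i(\alpha',\beta')=\lambda\iota. \]
Moreover, with $m_j=\iota/i(\alpha_j,\beta')$,
\begin{equation}\label{moment}
\sum_jm_j\,\ell_{\alpha_j}(f(\tau))^2=\lambda\,\ell_\alpha(X_\tau)^2.
\end{equation}
\end{prop}

\subsection{The cusps} Near $\tau=\infty$ we regard all maps as functions of $\sigma=\tau/\iota$, and we put $y=\im\sigma$. The Dehn twist about $\alpha$ acts by $\sigma\mapsto\sigma+1$. So $\F$ is invariant under this shift, and also under orientation-preserving mapping classes of $S'$.

By \eqref{asym} and \eqref{flat}, $X^*g_S\sim c_0|d\sigma|^2/y^3$ uniformly as $y\to\infty$. In this metric the half-plane above height $y$ has diameter $O(y^{-1/2})$. So each $f\in\F$ has a limit $N_\alpha(f)$ in the completion of $\T(S')$, with
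\begin{equation}\label{tail}
d\big(f(\sigma),N_\alpha(f)\big)\le Cy^{-1/2}
\end{equation}
for large $y$, uniformly in $f$. In particular $N_\alpha(f)$ depends continuously on $f$.

Let $\alpha'=\alpha_1+\dots+\alpha_r$ be the multicurve pinched at $N_\alpha(f)$. For large $y$, write $w_j,y_j,s,z$ for the coordinates of $f(\sigma)$ at $N_\alpha(f)$. Using $\sigma=-1/(\iota\tau)$ instead, we define $N_\beta(f)$ and $\beta'$. Every statement about $\alpha$ below has a counterpart for $\beta$.

\begin{lem}\label{slopes}
There are numbers $m_j>0$ with $\sum1/m_j=\lambda$ such that $y_j-m_jy$ is bounded on a half-plane $y\ge y_*$.
\end{lem}

\begin{proof}
Each $w_j$ maps a half-plane $y>y_0$ into $\HH$. By the Julia--Carath\'eodory theorem it has a \emph{slope} $m_j\ge0$, such that $y_j\ge m_j(y-y_0)$ and $w_j(R\sigma)/R\to m_j\sigma$ locally uniformly as $R\to\infty$. By \eqref{dist} and \eqref{tail}, $m_j>0$. By \eqref{asym},
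\begin{equation}\label{model}
y^3\Big(\sum_j\frac{|w_j'|^2}{y_j^3}+|s'|^2\Big)\to\lambda\qquad\text{uniformly as }y\to\infty.
\end{equation}
So a subsequence of $R^{3/2}s'(R\sigma)$ converges to a holomorphic map $\psi$ with $|\psi|^2=c/y^3$, where $c=\lambda-\sum1/m_j$. Polarizing gives
\[ \langle\psi(\sigma),\psi(\sigma')\rangle=c\,(2i)^3(\sigma-\bar\sigma')^{-3}. \]
As $\sigma'$ varies, the functions $(\sigma-\bar\sigma')^{-3}$ span an infinite-dimensional space, while $\psi$ has finitely many components. Hence $c=0$. In particular $r\ge1$.

Fix $y_*>y_0$, and suppose that $y_1(x_k+iy_*)\to\infty$ for some real numbers $x_k$. Translate by $x_k$ and pass to a subsequence. Then $s$ converges, and each $w_j$ either converges after subtracting real constants, or has $y_j\to\infty$ locally uniformly. In the first case the limit has slope at least $m_j$. In the second case the corresponding term of \eqref{model} tends to $0$, because $|w_j'|\le y_j/(y-y_0)$. The surviving limits satisfy \eqref{model}, so by the first paragraph their reciprocal slopes sum to $\lambda$. But that sum is at most $\lambda-1/m_1$.

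Thus every $y_j$ is bounded on the line $y=y_*$. Above that line, $y_j-m_jy$ is the Poisson integral of its boundary values, and so is bounded.
\end{proof}

For $A=\sum a_j\alpha_j$ with $a_j\ge0$, put $\|A\|^2=\sum a_j^2/m_j$. Define $\|B\|$ in the same way for $B$ supported on $\beta'$. Thus $\|\alpha'\|^2=\|\beta'\|^2=\lambda$.

\begin{lem}\label{schwarz}
We have $i(A,B)\le\iota\|A\|\|B\|$. If $\|A\|^2=\|B\|^2=\lambda$ and equality holds, then $f(\tau)=X_\tau(A,B)$.
\end{lem}

\begin{proof}
For large $R$ the plumbing annuli give $\Ext_A(f(iR))\le\sum a_j^2/y_j(iR)$, in the variable $\sigma$. Also $\Ext_A(f(iy))\le(R/y)\Ext_A(f(iR))$. Letting $R\to\infty$ gives $\Ext_A(f(iy))\le\|A\|^2/y$ for every $y>0$. In the variable $\tau$, this and its counterpart for $\beta$ read
\[ \Ext_A(f(iu))\le\iota\|A\|^2/u,\qquad\Ext_B(f(iu))\le\iota\|B\|^2u\qquad(u>0). \]
Now apply \eqref{gm}. If equality holds, then $f(iu)$ lies on the Teichm\"uller geodesic of $(A,B)$, at the point where $\Ext_A=i(A,B)/u$. So $f(\tau)=X_\tau(A,B)$ on the imaginary axis, and hence on $\HH$.
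\end{proof}

\subsection{Recurrence} Put $v_j=w_j-m_j\sigma$. We call $f$ \emph{$\alpha$-recurrent} if there are integers $n_k\to\infty$ such that $(v,z)(\sigma+n_k)\to(v,z)(\sigma)$ locally uniformly on a half-plane. This property is unchanged by the shift and by multitwists about $\alpha'$.

If $f(\tau)=X_\tau(A,B)$ for a filling pair $(A,B)$, then $A$ and $B$ have supports $\alpha'$ and $\beta'$. By \eqref{flat}, such an $f$ is both $\alpha$-recurrent and $\beta$-recurrent, and
\begin{equation}\label{mj}
m_j=\iota\,a_j/i(\alpha_j,B).
\end{equation}

\begin{lem}\label{exists}
For each $f\in\F$ there are integers $n_k$ and multitwists $T_k$ about $\alpha'$ such that the maps $f_k(\sigma)=T_kf(\sigma+n_k)$ converge to an $\alpha$-recurrent map $f_\infty\in\F$. Moreover $N_\alpha(f_\infty)=N_\alpha(f_k)=N_\alpha(f)$.
\end{lem}

\begin{proof}
Fix $\sigma_0$ in the half-plane $y>y_*$, where $y_*$ is large. Let $\Omega$ be the closure, under locally uniform convergence on this half-plane, of the set of maps
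\[ \big(v(\cdot+n)+c,\ z(\cdot+n)\big),\qquad n\in\Z,\ c\in\R^r. \]
The functions $\im v$ and $z$ are bounded. So $\Omega=K\times\R^r$ with $K$ compact, the second coordinate being $\re v(\sigma_0)$. The shift acts as a skew product, by translations, over a homeomorphism of $K$. Each $v_j$ takes values in a fixed horizontal strip. By the Schwarz--Pick lemma, $n$ shifts move the second coordinate by $O(\log n)$.

Give $\Omega$ the product of an invariant probability measure on $K$ with Lebesgue measure. This measure is invariant. The first $n$ iterates of a relatively compact set lie in a set of measure $O((\log n)^r)$, so wandering sets are null. By the recurrence theorem, $\Omega$ contains a recurrent point.

Write this point as a limit of the maps above, with $n=n_k$. Choose $T_k$ so that $0\le\re w_j(f_k(\sigma_0))\le1$ for all $j$. Then $f_k(\sigma_0)$ stays in a compact subset of $\T(S')$, so a subsequence of $f_k$ converges to some $f_\infty\in\F$. The $T_k$ fix $N_\alpha(f)$, which gives the last assertion. The pair $(v,z)$ of $f_\infty$ is the recurrent point, up to a real constant added to $v$.
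\end{proof}

\begin{lem}\label{identity}
If $f$ is $\alpha$-recurrent, then \eqref{moment} holds, with the $m_j$ of Lemma~\ref{slopes}.
\end{lem}

\begin{proof}
Apply Proposition~\ref{twist} at $\lim_{y\to\infty}X_\sigma$ and at $N_\alpha(f)$, and call the resulting families $P$ and $P'$. Fix $\sigma_0$ in a high half-plane. For $\sigma,\sigma'$ in that half-plane and $\nu\in\R$, put
\begin{align*}
E(\sigma,\sigma',\nu)={}&\big\langle P'[f(\sigma),f(\sigma');\nu m]-P'[f(\sigma),f(\sigma_0);0],\ \partial_\sigma f\big\rangle\\
&-\lambda\big\langle P[X_\sigma,X_{\sigma'};\nu]-P[X_\sigma,X_{\sigma_0};0],\ \partial_\sigma X\big\rangle,
\end{align*}
where $m=(m_1,\dots,m_r)$. The function $E(\sigma,\sigma',0)$ is holomorphic in $\sigma$ and antiholomorphic in $\sigma'$. By \eqref{dbar} and the definition of $\F$, its derivative in $\bar\sigma'$ vanishes on the diagonal, and therefore everywhere. Taking $\sigma'=\sigma_0$ shows that
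\begin{equation}\label{zero}
E(\sigma,\sigma',0)=0.
\end{equation}

Fix $\sigma$. For $n\in\Z$ and real $\eta\ne0$, put
\[ e_n(\eta)=E(\sigma,\ \sigma+n,\ n-1/\eta). \]
The terms coming from $S$ do not depend on $n$. The first term coming from $S'$ involves $P'\big(z(\sigma),\overline{z(\sigma+n)},\epsilon\big)$, where
\[ \epsilon_j=\frac{\eta}{\big(w_j(\sigma)-m_j\bar\sigma-\overline{v_j(\sigma+n)}\big)\eta-m_j}. \]
So $e_n$ extends holomorphically across $\eta=0$. It depends on $n$ only through $(v,z)(\sigma+n)$, and it does so continuously. By recurrence, for each fixed $n$ we have $e_{n+n_k}\to e_n$ uniformly on a complex neighborhood of $0$. Also $e_n(1/n)=0$ for $n\ne0$, by \eqref{zero}.

Suppose that some $e_n$ has a nonzero Taylor series at $0$. Choose $n$ so that its order of vanishing $p$ is least. The functions $\eta^{-p}e_{n+n_k}$ are then holomorphic near $0$, converge to $\eta^{-p}e_n$, and vanish at $1/(n+n_k)$. So $\eta^{-p}e_n$ vanishes at $0$, a contradiction.

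Hence $e_0$ vanishes near $0$. The real-analytic function $\nu\mapsto E(\sigma,\sigma,\nu)$ thus vanishes for large $\nu$, and so on all of $\R$. Differentiating at $\nu=0$ gives
\[ \partial_\sigma\Big(\sum_jm_j\ell_{\alpha_j}(f(\sigma))^2-\lambda\ell_\alpha(X_\sigma)^2\Big)=0. \]
The expression in parentheses is real and tends to $0$ as $y\to\infty$. So it vanishes on the half-plane, and by analyticity on $\HH$.
\end{proof}

\subsection{Square tilings} We now evaluate this identity at the opposite cusp.

\begin{lem}\label{recurrent}
Proposition~\ref{disc} holds when $f$ is $\alpha$-recurrent, with $\alpha'$ and $\beta'$ the pinched multicurves.
\end{lem}

\begin{proof}
Let $\tau=i/(\iota R)$ with $R\to\infty$. Then $\ell_\beta(X_\tau)\sim\pi/R$, so the collar lemma gives
\[ \ell_\alpha(X_\tau)\ge2\iota\log R-O(1). \]
Each coordinate $w$ of $f(\tau)$ at $N_\beta(f)$ is asymptotic to a positive multiple of $iR$. The curve $\alpha_j$ is represented by arcs of bounded length, together with $i(\alpha_j,\beta')$ arcs that cross plumbing annuli. Such an annulus is covered by a strip $-c<\im u<\im w+c$ with $c>0$ fixed. The arc runs from a bounded real point to $w$ plus a bounded real number. In the hyperbolic metric of the strip, which dominates that of the surface, these points are at distance at most $2\log R+O(1)$. Thus
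\[ \ell_{\alpha_j}(f(\tau))\le2\,i(\alpha_j,\beta')\log R+O(1). \]
Lemma~\ref{identity} now gives $\sum m_j\,i(\alpha_j,\beta')^2\ge\lambda\iota^2$.

Let $A$ have weights $a_j=m_j\,i(\alpha_j,\beta')/\iota$. Then $\|A\|^2\ge\lambda$ and $i(A,\beta')=\iota\|A\|^2$. Lemma~\ref{schwarz} forces $\|A\|^2=\lambda$ and $f(\tau)=X_\tau(A,\beta')$.

It follows that $f$ is $\beta$-recurrent. By symmetry, $f(\tau)=X_\tau(\alpha',B)$ for some $B$. Comparing horizontal foliations shows that $A$ is a multiple of $\alpha'$. They have equal norms, so $A=\alpha'$. The formula for $m_j$ is \eqref{mj}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{disc}]
Up to $\Mod(S')$, there are only finitely many filling pairs of unweighted multicurves with intersection number $\lambda\iota$. By Lemmas~\ref{exists} and~\ref{recurrent}, the points $N_\alpha(f)$, as $f$ ranges over all of $\F$, therefore lie in finitely many orbits. By symmetry, so do the points $N_\beta(f)$. Hence there is $\ell_0>0$ such that any curve of length less than $\ell_0$ on any $N_\beta(f)$ is pinched.

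Given $f$, take $f_k\to f_\infty$ as in Lemma~\ref{exists}. Then $N_\beta(f_k)\to N_\beta(f_\infty)$. So for large $k$ the multicurve $\beta'_k$ of $f_k$ contains the multicurve $\beta'_\infty$ of $f_\infty$. The two maps have the same $\alpha'$, so
\[ i(\alpha',\beta'_k)\ge i(\alpha',\beta'_\infty)=\lambda\iota. \]
Lemma~\ref{schwarz} gives $f_k(\tau)=X_\tau(\alpha',\beta_k')$. So $f_k$ is $\alpha$-recurrent, and therefore so is $f$. Now apply Lemma~\ref{recurrent} to $f$.
\end{proof}

\section{The five-punctured sphere}

This section is needed only for the converse in case (2) and for the value of $\lambda$ there. We relate a second-order equation to a symmetric square by an Euler transform. For Lam\'e equations this device is Halphen's transform, as interpreted by Reiter \cite{Re}.

\begin{prop}\label{five}
On $\T(S_{0,5})=\T(O_5)$ we have $g_{S_{0,5}}=4g_{O_5}$.
\end{prop}

\begin{proof}
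Let the five points be the roots of a monic quintic $F$. Let $\phi_\infty$ and $\phi_2$ be the Schwarzians of the Fuchsian developing maps with cusps and with cone points of order two, respectively. They are $O(x^{-4})$ at infinity, and have double poles at the roots with coefficients $1/2$ and $3/8$. The function
\[ K=(F'/F)^2-\tfrac54F''/F \]
has the same properties with coefficient $1$. We will show that
\begin{equation}\label{acc}
4\phi_2=\phi_\infty+K.
\end{equation}
Since $K$ is holomorphic in the roots, the proposition then follows from \eqref{dbar}.

Write $\phi_\infty=K/2+2p/F$, where $p$ is a polynomial of degree at most one. Put $\psi=(\phi_\infty+K)/4$, which defines a projective structure on the orbifold. Direct computation gives
\begin{align*}
L&:=\sqrt F\,(\partial^2+\tfrac12\phi_\infty)\sqrt F=\partial F\partial+\tfrac3{16}F''+p,\\
M&:=\sqrt F\,(\partial^3+2\psi\partial+\psi')\sqrt F\\
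&\phantom{:}=F\partial^3+\tfrac32F'\partial^2+(\tfrac9{16}F''+p)\partial+\tfrac1{32}F'''+\tfrac12p'.
\end{align*}
These operators satisfy
\[ M_x(x-z)^{-1/2}=L_z\,\partial_x(x-z)^{-1/2}. \]
Indeed, both sides are linear in $(F,p)$, and we may translate so that $z=0$. For $(F,p)=(x^k,0)$ with $0\le k\le5$, both equal $\frac1{32}(k-3)(k-4)(k-5)x^{k-7/2}$. For $F=0$, both equal $-\frac12p(0)x^{-3/2}$.

It follows that $M_x|x-z|^{-1}=L_z\partial_x|x-z|^{-1}$ off the diagonal. This also holds as distributions: each term is homogeneous of half-integer bidegree in $(x-z,\bar x-\bar z)$, so no derivative of a delta function can appear.

Let $\rho|dz|$ be the cusped hyperbolic metric, and put $W=1/(\rho|F|)$. Then $LW=0$ away from the roots. At the roots $W$ has logarithmic singularities and $F\partial W$ is bounded. At infinity $W$ is $|z|^{-3}$ times a smooth function of $1/z$. Define
\[ Y(x)=\int_\C\frac{W(z)}{|x-z|}\,dA(z)>0. \]
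We claim that $MY=0$. Let $G(z)$ be the pairing of $\partial_x|x-z|^{-1}$ with a test function of $x$. We must show that $\int W\,LG\,dA=0$. Integration by parts leaves only integrals of $F(W\partial G-G\partial W)\,d\bar z$ over circles. Near the roots the integrand is bounded. Near infinity $G$ is $z^{-1}|z|^{-1}$ times a smooth function of $1/z$, so the leading terms cancel and the integrand is $O(|z|^{-2})$. All the boundary terms tend to zero, proving the claim.

Since $Y$ is real, it is also killed by $\overline M$. So locally $|F|Y=\sum H_{ab}v_a\bar v_b$, where $H\ne0$ is a constant Hermitian matrix and the $v_a$ are a basis of solutions of $v'''+2\psi v'+\psi'v=0$. The monodromy of this equation is the adjoint of the holonomy of $\psi$. It preserves $H$, because $|F|Y$ is single-valued.

The set of $F$ for which $\psi=\phi_2$ is closed. It contains $x^5-1$, since no nonzero differential $(a+bx)\,dx^2/(x^5-1)$ is invariant under the rotation of order five. It is also open. Indeed, near one of its points $\psi$ is a quasi-Fuchsian structure, with irreducible adjoint holonomy. Then $H$ is nondegenerate, and the adjoint holonomy, being self-dual, is isomorphic to its complex conjugate. So the holonomy is conjugate in $\mathrm{PSL}_2(\C)$ to its complex conjugate. The two ends of the quasi-Fuchsian group are therefore mirror images, and $\psi=\phi_2$. The space of quintics with distinct roots is connected, so \eqref{acc} holds.
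\end{proof}

\section{Proof of Main Theorem}

The converse statement and the values of $\lambda$ follow from the paragraph on coverings in Section 2 and from Proposition~\ref{five}.

Let $I$ be as in the theorem. By Lemma~\ref{minimal}, after composing with an orientation-reversing mapping class if necessary, $I$ is holomorphic. By Proposition~\ref{extend} it is defined on all of $\T(S)$. So Proposition~\ref{disc} applies to $f(\tau)=I(X_\tau(\alpha,\beta))$ for every filling pair $(\alpha,\beta)$. We first record a way to see that no punctures have been filled in.

\begin{lem}\label{fill}
Let $S''\subset S'$ be the complement of a finite set, and let $h\colon S''\to S/Z$ be an orbifold covering. Suppose that $I(X)$ is obtained from $h^*X$ by filling in $S'-S''$. Suppose also that, for some filling pair and some $X=X_\tau$, each $\alpha_j$ has a representative in $h^*X$ of hyperbolic length $\ell_\alpha(X)/m_j$. Then $S''=S'$.
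\end{lem}

\begin{proof}
Otherwise the Schwarz lemma gives $\ell_{\alpha_j}(I(X))<\ell_\alpha(X)/m_j$ for all $j$. Since $\sum1/m_j=\lambda$, this contradicts \eqref{moment}.
\end{proof}

\begin{proof}[Proof of the Main Theorem when $\xi(S)=1$]
The surfaces $S_{1,1}$ and $S_{0,4}$ have the same quotient $S/Z$, so we may take $S=S_{1,1}$ and $\iota=1$. Then $X_\tau=(\C-\Lambda)/\Lambda$ with $\Lambda=\Z+\tau\Z$, and these surfaces make up $\T(S)$.

The surface $I(X_\tau)=X_\tau(\alpha',\beta')$ is tiled by copies of the fundamental parallelogram of $\Lambda$. The complement $S''$ of the vertices is therefore an orbifold cover of $(\C-\Lambda)/(\Lambda\rtimes\{\pm1\})=X_\tau/Z$. The curve $\alpha_j$ has flat length $i(\alpha_j,\beta')=1/m_j$, so its hyperbolic length in $S''$ is $\ell_\alpha/m_j$. Lemma~\ref{fill} completes the proof.
\end{proof}

\begin{proof}[Proof of the Main Theorem when $\xi(S)\ge2$]
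By Proposition~\ref{disc}, $I$ preserves Teichm\"uller distance on each disc $X_\tau(\alpha,\beta)$. Weighted curves are dense among measured foliations, so the pairs of points lying on such a disc are dense in $\T(S)\times\T(S)$. Hence $I$ preserves Teichm\"uller distance.

Let $\Sigma$ be the closed surface underlying $S/Z$, and let $B$ be its set of cusps and cone points. For $S_{1,2}$ and $S_{2,0}$ this is a sphere with five or six marked points, and otherwise $\Sigma-B=S$. Theorem~\ref{bs} gives a branched covering $h\colon\Sigma'\to\Sigma$ inducing $I$, where $S'=\Sigma'-B'$. It remains to find its behavior over $B$.

For a filling pair $(\alpha,\beta)$, the quadratic differential of $X_i(\alpha,\beta)$ is $Z$-invariant. It descends to a differential $q$ on $\Sigma$ of area $\iota/|Z|$. The pullback $h^*q$ has poles only in $B'$ and generates the image geodesic. So it is the flat structure of $X_i(\alpha',\beta')$, scaled so that the squares have some side $\kappa$. Comparing areas gives
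\[ \kappa^2=\frac{\deg h}{\lambda|Z|}. \]
Thus every maximal horizontal cylinder of $h^*q$ in $S'$ has height $\kappa$, and $\kappa$ does not depend on $(\alpha,\beta)$.

The differential $q$ has a single horizontal cylinder $C$. Its core $\gamma$ can be any essential curve in $\Sigma-B$, by a suitable choice of $\alpha$. Its height $b$ is $1/2$ if $\gamma$ bounds a disc whose marked points are exactly two cone points. Otherwise $b=1$.

A component of $h^{-1}(C)$ is a maximal cylinder unless one of its boundary circles avoids all zeros and punctures. A vertex of valence at least two in the critical graph of $q$ lifts only to zeros and punctures. So such a circle lies over a segment joining two simple poles, and $\gamma$ bounds a twice-marked disc on that side. This can happen on at most one side of $\gamma$. We conclude:
\begin{quote}
Either $\kappa=b$, or else $\kappa=2b$ and $\gamma$ bounds a disc with exactly two marked points, all of whose preimages lie in $S'$ and have local degree two.
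\end{quote}

If $\Sigma-B$ is not a five-punctured sphere, some $\gamma$ bounds no twice-marked disc, and so $\kappa=1$. If $S=S_{1,2}$, both values of $b$ occur, and again $\kappa=1$. The only other possibility is that $S=S_{0,5}$ and $\kappa=2$. In that case every point of $h^{-1}(B)$ lies in $S'$ and has local degree two. Then $h$ is an orbifold covering $S'\to O_5$, which is case (2).

Suppose that $\kappa=1$. The curves with $b=1/2$ show that all preimages of cone points lie in $S'$ and have local degree two. So the complement $S''$ of the preimages of the cusps is an orbifold cover of $S/Z$. Now choose $\gamma$ with $b=1$. The $\alpha_j$ are then the components of $h^{-1}(\gamma)$. They have flat lengths $\iota/m_j$, while $\alpha$ has flat length $\iota$. As all these curves cover $\gamma$, the hyperbolic length of $\alpha_j$ in $S''$ is $\ell_\alpha/m_j$. By Lemma~\ref{fill}, $S''=S'$, which is case (1).
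\end{proof}

\begin{proof}[Proof of Corollary~\ref{local}]
A local isometry is minimal, and if $\xi(S)=1$ it is holomorphic or antiholomorphic. So the Main Theorem applies. The compact orbifold $O_5$ is not finitely covered by $S_{0,5}$. The isometry is therefore induced by a covering $h\colon S\to S/Z$ of degree $|Z|$.

It suffices to see that this covering is unique up to a homeomorphism of $S$. This is clear if $|Z|=1$. If $|Z|=2$, then $S/Z$ is a sphere with at most one cusp, and $h$ is determined by being branched over every cone point. If $S=S_{0,4}$, the cusp has four preimages. Then $h$ extends to the universal covering of the sphere with three cone points of order two.
\end{proof}

\end{document}
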